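\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\BV}[1]{\left|#1\right|_{BV}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{maincorollary*}{Main Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Order of convergence]{The order of convergence of the Engquist--Osher
scheme for degenerate convection--diffusion equations}
\author{Claude}
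\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a logarithmic factor, the $L^1$ error of the semi-discrete
Engquist--Osher scheme for $u_t+\nabla\cdot f(u)=\Delta A(u)$, for every
Lipschitz flux $f$, every nondecreasing Lipschitz function $A$, and in every
dimension. With mesh size $h$, the largest error at time $t$ per unit of
initial total variation is of size
$h+\sqrt t\,\sup\bigl(h|f'|/\sqrt{A'+h|f'|}\bigr)$. Thus, up to logarithms, the
order is $1/(2-2\alpha)$ when $|f'|\le K(A')^\alpha$ with $0\le\alpha\le1/2$.
It is always at least $1/2$, and it equals $1$ when $|f'|^2\le KA'$, however
degenerate $A$ may be.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the accuracy of upwind difference approximations to the
Cauchy problem
\begin{equation}\label{eq:main}
 \begin{cases}
  u_t+\nabla\cdot f(u)=\Delta A(u), & x\in\R^d,\ t>0,\\
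  u(0,x)=u_0(x), & x\in\R^d.
 \end{cases}
\end{equation}
The functions $f$ and $A$ are Lipschitz continuous and $A'\ge0$. Nothing is
assumed about the set where $A'$ vanishes. Hence \eqref{eq:main} includes
scalar conservation laws, the porous medium equation, the Stefan problem, and
equations that are hyperbolic in one range of $u$ and parabolic in another.

Solutions may be discontinuous, and they are selected by an entropy condition.
Uniqueness is due to Kru\v{z}kov \cite{Kruzkov} for $A=0$ and to Carrillo
\cite{Carrillo} for general $A$; see also \cite{KR2003}. Convergence of
monotone difference schemes to the entropy solution was proved by Evje and
Karlsen \cite{EK2000} and by Karlsen and Risebro \cite{KR2001}.

Let $h$ be the mesh size and let $u_0$ have bounded variation. For conservation
laws, Kuznetsov \cite{Kuznetsov} bounded the $L^1$ error by
$\mathcal O(h^{1/2})$, and this is sharp \cite{TangTeng,Sabac}. For nonlinear
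degenerate diffusion, Karlsen, Koley and Risebro \cite{KKR} obtained the local
bound $\mathcal O(h^{1/11})$ for the semi-discrete Engquist--Osher scheme in
one dimension. Karlsen, Risebro and Storr\o sten improved this to
$\mathcal O(h^{1/3})$ for data with $A(u_0)_x\in BV$ \cite{KRS1}, and they
proved the local bound $\mathcal O(h^{2/(19+d)})$ in $d$ dimensions
\cite{KRS2}. These are the best published rates for general $A$ that we know
of. No exponent above $1/2$ can hold for the whole class \eqref{eq:main}.
Nevertheless, the experiment in \cite{KKR} shows first order convergence for a
strongly degenerate equation with a discontinuous solution. One is therefore
led to ask for the order of the scheme for each given pair $(f,A)$.

Viscous approximations suggest an answer. In one dimension, upwinding formally
changes the diffusion coefficient from $A'$ to $A'+h\abs{f'}/2$. By the
continuous dependence estimate of Cockburn and Gripenberg \cite{CG}, such a
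change moves the solution by at most a constant times
$\sqrt t\,\sup(\sqrt{A'+h\abs{f'}/2}-\sqrt{A'})\BV{u_0}$. The supremum is
comparable to
\begin{equation}\label{eq:omega}
 \omega(h)=\esssup\frac{h\abs{f'}}{\sqrt{A'+h\abs{f'}}}.
\end{equation}
This heuristic ignores the discretization of $\Delta A(u)$, which is the main
difficulty in \cite{KKR,KRS1,KRS2}. We prove that it gives the right answer
once a term of size $h$ is added: for fixed $t$ and small $h$,
\[
 \norm{u_h(t)-u(t)}_{L^1(\R^d)}
 \le C\bigl(h+\sqrt t\,\omega(h)\bigr)\abs{\log h}^3\BV{u_0}.
\]
For every pair $(f,A)$ this estimate is sharp up to the logarithm, and every
order between $1/2$ and $1$ occurs. We do not know whether the logarithm can be
removed for all $f$ and $A$. The condition for first order is
$\abs{f'}^2\le KA'$. Conditions of this kind are familiar from error analysis
in $H^{-1}$; see, e.g., \cite{AWZ}.

The proof compares the schemes with mesh sizes $h$ and $h/2$ along a path of
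monotone, translation invariant equations. The derivative of the solution along
the path is the response of the linearized equation to a perturbation of its
jump kernel. We multiply this perturbation by a \emph{complex} parameter. For
small real values of the parameter the linearized evolution is an $L^1$
contraction, and for small complex values an $H^{-1}$ estimate bounds it by a
power of $1/h$. Analyticity converts this power into a logarithm. Only bounds
on the coefficients of the linearized equation are used, which is why $A$ can
be arbitrary.

Section~\ref{sec:prelim} contains the definitions, the basic properties of the
scheme, and the statement of the results. The proofs are in
Section~\ref{sec:proof}, and Section~\ref{sec:examples} gives examples.

\section{Preliminaries}\label{sec:prelim}

Fix a compact interval $I$ of positive length and Lipschitz functions
$f=(f_1,\dots,f_d):I\to\R^d$ and $A:I\to\R$, with $A$ nondecreasing. We put
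$\abs{f'}=\max_i\abs{f_i'}$. The supremum in \eqref{eq:omega} is taken over
$I$, with $0/0=0$. We write $\norm{\cdot}_p$ for the norm of $L^p(\R^d)$, and
$\BV{v}$ for the sum of the total variations of the measures $\partial_iv$.
Unless otherwise stated, $C$ denotes positive constants depending only on $d$.

A function $u_0:\R^d\to I$ is called \emph{admissible} if $\BV{u_0}<\infty$
and $u_0-c\in L^1(\R^d)$ for some $c\in I$. The usual class
$L^1\cap L^\infty\cap BV$ corresponds to $c=0$.

\begin{definition}
An entropy solution of \eqref{eq:main} is a function $u$ with values in $I$
such that, for every $T>0$,
\begin{enumerate}[label=\textbf{D}.\arabic*]
\item $u-c\in C([0,T];L^1(\R^d))$ and $u(0)=u_0$;
\item\label{D2} $\nabla A(u)\in L^2((0,T)\times\R^d)$;
\item\label{D3} for all $\kappa\in I$, in the sense of distributions,
\[
 \abs{u-\kappa}_t+\nabla\cdot\bigl(\sgn(u-\kappa)(f(u)-f(\kappa))\bigr)
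 \le\Delta\abs{A(u)-A(\kappa)}.
\]
\end{enumerate}
\end{definition}

There is at most one entropy solution \cite{Carrillo,KR2003}. Taking for
$\kappa$ the endpoints of $I$ shows that it is a weak solution.

For $j\in\Z^d$ let $I_j=hj+(-h/2,h/2]^d$ and
$D_i^\pm v_j=\pm(v_{j\pm e_i}-v_j)/h$. Write $f_i=f_i^++f_i^-$, where
$(f_i^+)'=\max(f_i',0)$ and $(f_i^-)'=\min(f_i',0)$. The semi-discrete
Engquist--Osher scheme is
\begin{equation}\label{eq:scheme}
 \begin{cases}
 \displaystyle
 \frac{d}{dt}u_j+\sum_{i=1}^d\bigl(D_i^-f_i^+(u_j)+D_i^+f_i^-(u_j)\bigr)
 =\sum_{i=1}^dD_i^-D_i^+A(u_j),\\[2mm]
 \displaystyle u_j(0)=h^{-d}\int_{I_j}u_0\,dx,
 \end{cases}
\end{equation}
and we set $u_h(t,x)=u_j(t)$ for $x\in I_j$.

It is convenient to regard \eqref{eq:scheme} as an equation on $\R^d$. For a
finite measure $\mu$ with compact support, put
$\cL_\mu v=\mu*v-\mu(\R^d)v$. By a \emph{jump equation} we mean an equation
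\begin{equation}\label{eq:jump}
 v_t=\sum_k\cL_{\mu_k}g_k(v)
\end{equation}
with finitely many terms, where $\mu_k\ge0$ and each $g_k:\R\to\R$ is
nondecreasing and Lipschitz. This is an ordinary differential equation in
$c+L^1\cap L^\infty$ with a Lipschitz right-hand side. The function $u_h$
solves \eqref{eq:jump} with indices $\abs k\le d$, functions $g_0=A$ and
$g_{\pm i}=\pm f_i^\pm$ (extended by constants outside $I$), and measures
\begin{equation}\label{eq:measures}
 \mu_0^h=h^{-2}\sum_{i=1}^d(\delta_{he_i}+\delta_{-he_i}),\qquad
 \mu_{\pm i}^h=h^{-1}\delta_{\pm he_i}.
\end{equation}
Let $S_h(t)$ be the solution operator of this jump equation. It acts also on
data that are not piecewise constant.

For $\mu\ge0$ and $g$ nondecreasing we have Kato's inequality
\begin{equation}\label{eq:kato}
 \sgn(v-\tilde v)\,\cL_\mu\bigl(g(v)-g(\tilde v)\bigr)
 \le\cL_\mu\abs{g(v)-g(\tilde v)},
\end{equation}
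and its analogue for positive parts. Consequently a jump equation contracts
$L^1$ distances and preserves order. Since it commutes with translations, it
does not increase $\BV{\cdot}$. In particular,
\begin{equation}\label{eq:initial}
 \norm{u_h(t)-S_h(t)u_0}_1\le\norm{u_h(0)-u_0}_1\le h\BV{u_0}.
\end{equation}

We need two more standard facts. The first is a version of Kuznetsov's
vanishing viscosity estimate \cite{Kuznetsov}; compare \cite{EK2002}. From now
on $Q=[-1,1]^d$.

\begin{lemma}\label{lem:visc}
Let $v$ solve \eqref{eq:jump}, and let $\tilde v$ solve the same equation with
an additional term $\cL_\nu g(\tilde v)$. Assume that $\nu\ge0$ is symmetric
and supported in $Q$, that $0\le g'\le1$, and that $v(0)=\tilde v(0)=u_0$ is
admissible. Then, for $T\ge1$,
\[
 \norm{\tilde v(T)-v(T)}_1\le C(1+\nu(Q))\sqrt T\BV{u_0}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a standard mollifier of radius $R=\sqrt T$, and set
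\[
 \Phi(t)=\iint\varphi(x-y)\abs{\tilde v(t,x)-v(t,y)}\,dx\,dy.
\]
This differs from $\norm{\tilde v(t)-v(t)}_1$ by at most $CR\BV{u_0}$. Applying
\eqref{eq:kato} to $\tilde v$ and the translates of $v$, we see that the terms
common to the two equations contribute a nonpositive amount to $\Phi'$. For the
additional term we use \eqref{eq:kato} with the constant $v(t,y)$, and get
\[
 \Phi'\le\iint(\cL_\nu\varphi)(x-y)\abs{g(\tilde v(t,x))-g(v(t,y))}\,dx\,dy.
\]
The integral would vanish if $v(t,y)$ were replaced by $v(t,x)$. By the
symmetry of $\nu$ we have $\abs{\cL_\nu\varphi}\le C\nu(Q)R^{-d-2}$, and
$\cL_\nu\varphi$ is supported in a ball of radius $CR$. Hence
\[
 \Phi'\le\BV{u_0}\int\abs y\abs{\cL_\nu\varphi(y)}\,dy
 \le C\nu(Q)R^{-1}\BV{u_0},
\]
and integration over $[0,T]$ gives the result.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $u_0$ be admissible and $h_n\to0$. If $S_{h_n}(\cdot)u_0\to u$ in
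$c+C([0,T];L^1)$ for every $T$, then $u$ is the entropy solution.
\end{lemma}

\begin{proof}
Let $v=S_h(\cdot)u_0$. By \eqref{eq:kato},
$\abs{v-\kappa}_t\le\sum_k\cL_{\mu_k^h}\abs{g_k(v)-g_k(\kappa)}$. Moving the
differences onto a test function and using $f_i=g_i-g_{-i}$, we obtain
\ref{D3} in the limit. Next let $\Psi'=A-A(c)$ and $G_k'=\Psi'g_k'$, with
$\Psi(c)=G_k(c)=0$. Since $\Psi'$ is nondecreasing,
$\Psi'(v)\cL_{\mu_k^h}g_k(v)\le\cL_{\mu_k^h}G_k(v)$, and the right side has
integral zero. We multiply the equation by $\Psi'(v)$ and use this for
$k\ne0$, which gives
$\sum_i\int_0^T\norm{D_i^+A(v)}_2^2dt\le\int\Psi(u_0)\,dx$. This
implies~\ref{D2}.
\end{proof}

We measure the error of the scheme by
\[
 \cE(h,t)=\sup\left\{\frac{\norm{u_h(t)-u(t)}_1}{\BV{u_0}}:
 u_0\text{ admissible and nonconstant}\right\}.
\]

\begin{maintheorem*}
Let $f$ and $A$ be Lipschitz, with $A$ nondecreasing, and put
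$\varrho=\varrho(h,t)=h+\sqrt t\,\omega(h)$, with $\omega$ given by
\eqref{eq:omega}. There is a constant $C$, depending only on $d$, such that for
all $h>0$ and $t>0$
\begin{equation}\label{eq:result}
 \frac{\varrho}{C}\le\cE(h,t)\le
 C\varrho\,\log^3\Bigl(2+\frac{\sqrt{t\norm{A'}_{L^\infty(I)}}}{\varrho}\Bigr).
\end{equation}
\end{maintheorem*}

No condition is imposed on $\nabla A(u_0)$, and no viscosity is added to the
scheme. The upper bound also holds for the piecewise linear interpolant used in
\cite{KKR}, whose $L^1$ distance from $u_h$ is at most $h\BV{u_0}$. If $A=0$
the logarithm is a constant, and we recover Kuznetsov's estimate. The lower
bound concerns the worst initial function, which may depend on $h$ and $t$.

\begin{maincorollary*}
Let $t>0$ and $0\le\alpha\le1/2$. If, for some constant $K$,
\begin{equation}\label{eq:alpha}
 \abs{f'}\le K(A')^\alpha\quad\text{a.e.\ in }I,
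\end{equation}
then $\cE(h,t)=\mathcal O\bigl(h^{1/(2-2\alpha)}\abs{\log h}^3\bigr)$ as
$h\to0$. Conversely, if $\cE(h,t)=\mathcal O\bigl(h^{1/(2-2\alpha)}\bigr)$,
then \eqref{eq:alpha} holds for some $K$.
\end{maincorollary*}

Here $0^0=1$, so that \eqref{eq:alpha} always holds with $\alpha=0$.

\section{Proof of the main theorem}\label{sec:proof}

We first prove an estimate for linear equations on the unit scale. We then
deduce the upper bound in \eqref{eq:result}, and finally prove the lower bound
and the corollary.

\subsection{A linear estimate}
Define a probability measure $\gamma_1$ on $\R$ and a measure $\gamma$ on $Q$
by
\[
 \gamma_1=\tfrac12\delta_0+\tfrac14\mathbf 1_{[-1,1]}(y)\,dy,\qquad
 \gamma=12\,\gamma_1^{\otimes d}.
\]
The factor $12$ makes $\int y_i^2\,d\gamma=2$, as for $\mu_0^h$. We write
$\hat\mu(\xi)=\int e^{-\mathrm i\xi\cdot y}d\mu(y)$. Since
$\hat\gamma_1(\xi)=\frac12(1+\xi^{-1}\sin\xi)$, we have
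\begin{equation}\label{eq:gamma}
 \hat\gamma(0)-\hat\gamma(\xi)\ge C^{-1}\min(\abs\xi^2,1).
\end{equation}

Let $N\ge3$, $T\ge1$ and $0<\sigma\le1$, and put $\ell=\log N$. Suppose that
measures $\mu_k,m_k$ and functions $a_k$ are given for $\abs k\le d$, with the
following properties.
\begin{enumerate}[label=\textbf{A}.\arabic*]
\item\label{A1} The $\mu_k$ are nonnegative, supported in $Q$, and of mass at
most $C_0$. The measure $\mu_0$ is symmetric and $\mu_0\ge\sigma\gamma$. With
$p(\xi)=\hat\mu_0(0)-\hat\mu_0(\xi)$, we have
$\abs{\hat\mu_k(\xi)-\hat\mu_k(0)}^2\le C_0p(\xi)$ for $k\neq0$.
\item\label{A2} The $m_k$ are real signed measures with
$\abs{m_k}\le C_0\gamma$ and $m_k(\R^d)=0$. Moreover, $\int y\,dm_0(y)=0$.
\item\label{A3} The $a_k$ belong to $C([0,T];L^\infty(\R^d))$, with
$1\le a_0\le N$ and $0\le a_k\le\sqrt{2a_0}$ for $k\ne0$.
\end{enumerate}
In this subsection constants may depend on $C_0$, which in the application
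depends only on $d$. For $\eps\in\mathbb C$, let $U_\eps(t_1,t_0)$ be the
solution operator, from time $t_0$ to time $t_1\ge t_0$, of
\begin{equation}\label{eq:linear}
 z_t=\sum_k\cL_{\mu_k+\eps m_k}(a_kz).
\end{equation}
The generator is bounded on every complex $L^p$ space, and $U_\eps$ is an
entire function of $\eps$. Operator norms are taken in $L^1$ unless otherwise
indicated.

\begin{proposition}\label{prop:linear}
Under \ref{A1}--\ref{A3},
\[
 \norm{\partial_\eps U_\eps(T,0)\big|_{\eps=0}}\le C\sigma^{-1}\ell^2\sqrt T.
\]
\end{proposition}

We prepare the proof with four lemmas. Let $\Lambda=N^{-1}-\cL_{\mu_0}$, which
is the Fourier multiplier with symbol $N^{-1}+p$. With
$\langle\cdot,\cdot\rangle$ the inner product of $L^2$, put
$\langle y,z\rangle_*=\langle\Lambda^{-1}y,z\rangle$. The corresponding norm
satisfies
\begin{equation}\label{eq:norms}
 C^{-1}\norm z_2\le\norm z_*\le\sqrt N\norm z_2.
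\end{equation}
For a path $z\in C^1(J;L^2)$ on $J=[t_0,t_1]$, define
\[
 \cD_J(z)=\int_J\int a_0\abs z^2dx\,dt,\qquad
 [z]_J^2=\sup\sum_i\norm{z(s_{i+1})-z(s_i)}_*^2,
\]
where the supremum is over all partitions $(s_i)$ of $J$. As functions of $J$,
the first quantity is additive and the second is superadditive.

Solutions of $v_t=-\Lambda(a_0v)$ lose the energy $\frac12\norm v_*^2$ at the
rate $\int a_0\abs v^2dx$, regardless of the regularity of $a_0$. This is the
identity behind the duality estimate of Pierre and Schmitt \cite{PS}. The first
lemma shows that the lost energy also controls the displacement of $v$.
Inequalities of this form occur in the study of products of projections; see
\cite{Sakai}.

\begin{lemma}\label{lem:displacement}
If $v$ is a complex $L^2$ solution of $v_t=-\Lambda(a_0v)$ on $J$, then
$[v]_J^2\le4\cD_J(v)$.
\end{lemma}

\begin{proof}
By additivity it is enough to bound $\norm{v(t_1)-v(t_0)}_*^2$. Let
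\[
 \Theta(t)=\int_{t_0}^ta_0v\,ds,\qquad \Xi(t)=\int_{t_0}^ta_0\abs v\,ds.
\]
Then $\abs\Theta\le\Xi$ and $v(t)-v(t_0)=-\Lambda\Theta(t)$. We differentiate
$\Real\langle v,\Theta\rangle$, use $v_t=-\Lambda\Theta_t$, and integrate over
$J$. At time $t_1$ this gives
\[
 \Real\langle v,\Theta\rangle
 =\cD_J(v)-\tfrac12\langle\Lambda\Theta,\Theta\rangle.
\]
Since $\mu_0\ge0$, we have $\abs v_t\le-\Lambda(a_0\abs v)=-\Lambda\Xi_t$
almost everywhere. As $\Xi\ge0$, the same computation gives, at time $t_1$,
\[
 \langle\abs v,\Xi\rangle
 \le\cD_J(v)-\tfrac12\langle\Lambda\Xi,\Xi\rangle\le\cD_J(v).
\]
Therefore
\[
 \tfrac12\norm{v(t_1)-v(t_0)}_*^2=\tfrac12\langle\Lambda\Theta,\Theta\rangle
 \le\cD_J(v)+\langle\abs v,\Xi\rangle\le2\cD_J(v).\qedhere
\]
\end{proof}

The second lemma is the endpoint case of an inequality of Young \cite{Young},
and we follow his argument.

\begin{lemma}\label{lem:young}
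For $y,z\in C^1(J;L^2)$ and every integer $n\ge1$,
\[
 \abs{\int_J\langle y-y(t_0),z_t\rangle_*\,dt}
 \le[y]_J\Bigl((1+\log n)[z]_J+n^{-1/2}\int_J\norm{z_t}_*dt\Bigr).
\]
\end{lemma}

\begin{proof}
Divide $J$ into $n$ intervals $J_i=[s_i,s_{i+1}]$ on which $\norm{z_t}_*$ has
the same integral. The integral in the statement differs from
\[
 \Sigma=\sum_i\langle y(s_i)-y(t_0),z(s_{i+1})-z(s_i)\rangle_*
\]
by at most $n^{-1}\sum_i[y]_{J_i}\int_J\norm{z_t}_*dt$, and
$\sum_i[y]_{J_i}\le\sqrt n\,[y]_J$. Deleting an interior point $s_i$ from a
partition changes $\Sigma$ by
$\langle y(s_i)-y(s_{i-1}),z(s_{i+1})-z(s_i)\rangle_*$, up to sign. If there
are $q$ interior points, the Cauchy--Schwarz inequality shows that one of these
changes has modulus at most $[y]_J[z]_J/q$. When no interior point is left, the
sum is zero. Hence $\abs\Sigma\le[y]_J[z]_J\sum_{q=1}^{n-1}1/q$.
\end{proof}

These two lemmas allow us to extend the energy estimate to complex $\eps$.

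\begin{lemma}\label{lem:energy}
Let $\eps_0=\sigma/(C_1\ell)$, with $C_1$ a sufficiently large constant. If
$\abs\eps\le\eps_0$ and $t_1-t_0\le1$, then every $L^2$ solution of
\eqref{eq:linear} satisfies $\norm{z(t_1)}_*\le C\norm{z(t_0)}_*$.
\end{lemma}

\begin{proof}
By \ref{A2}, both $\abs{\hat m_0}$ and $\abs{\hat m_k}^2$ are at most
$C\min(\abs\xi^2,1)$. By \ref{A1} and \eqref{eq:gamma}, this is at most
$Cp/\sigma$. Let $E$ be the multiplier with symbol
$\eps\hat m_0/(N^{-1}+p)$. Its norm with respect to $\norm\cdot_*$ is at most
$C/(C_1\ell)$, and we take $C_1$ so large that this is at most $1/2$. Equation
\eqref{eq:linear} reads
\[
 z_t=-(1-E)\Lambda(a_0z)+G,\qquad
 G=N^{-1}a_0z+\sum_{k\ne0}\cL_{\mu_k+\eps m_k}(a_kz).
\]
The operators in the last sum have symbols bounded by $C\sqrt p$. Thus \ref{A3}
and \eqref{eq:norms} give
\begin{equation}\label{eq:G}
 \norm G_*\le C\norm{\sqrt{a_0}\,z}_2,\qquad
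 \norm{z_t}_*\le C\sqrt N\norm{\sqrt{a_0}\,z}_2.
\end{equation}
Define $B$ by $1-B=(1-E)^{-1}$. Its norm with respect to $\norm\cdot_*$ is also
at most $C/(C_1\ell)$, and
\begin{equation}\label{eq:forced}
 z_t=-\Lambda(a_0z)+F,\qquad F=Bz_t+(1-B)G.
\end{equation}

Let $\tau\le1$, and consider first intervals $J=[t_0,t_1]$ of length at most
$\tau$. Put $X_J^2=[z]_J^2+\cD_J(z)$, which is finite and superadditive. By
\eqref{eq:G},
\[
 \int_J\norm G_*dt\le C\sqrt\tau X_J,\qquad
 \int_J\norm{z_t}_*dt\le C\sqrt NX_J.
\]
We apply Lemma~\ref{lem:young} to $y$ and $Bz$, with $n=\lceil N\rceil$. For
every $y\in C^1(J;L^2)$ we obtain
\begin{equation}\label{eq:F}
 \abs{\int_J\langle y-y(t_0),F\rangle_*dt}\le\vartheta[y]_JX_J,\qquad
 \norm{\int_JF\,dt}_*\le\vartheta X_J,
\end{equation}
where $\vartheta=C(C_1^{-1}+\sqrt\tau)$. Fix the constants $C_1$ and $\tau$ so
that $\vartheta\le10^{-3}$.

Write $z=v+y$ on $J$, where $v_t=-\Lambda(a_0v)$ and $v(t_0)=z(t_0)$. Then
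$y_t=-\Lambda(a_0y)+F$ and $y(t_0)=0$. Lemma~\ref{lem:displacement} gives
\begin{equation}\label{eq:v}
 [v]_J\le2\cD_J(z)^{1/2}+2\cD_J(y)^{1/2},
\end{equation}
and so $[y]_J\le3X_J+2\cD_J(y)^{1/2}$. By the energy identity for $y$ and
\eqref{eq:F},
\[
 \tfrac12\norm{y(t_1)}_*^2+\cD_J(y)
 \le\vartheta X_J\bigl(3X_J+2\cD_J(y)^{1/2}\bigr)
 \le5\vartheta X_J^2+\tfrac12\cD_J(y).
\]
Hence $\norm{y(t_1)}_*^2+\cD_J(y)\le10\vartheta X_J^2$. Together with
\eqref{eq:v} this yields
\[
 \norm{z(t_1)-z(t_0)}_*^2\le\bigl([v]_J+\norm{y(t_1)}_*\bigr)^2
 \le8\cD_J(z)+100\vartheta X_J^2.
\]
The same inequality holds on every subinterval of $J$. Summing over a partition
and taking the supremum, we find $X_J^2\le9\cD_J(z)+X_J^2/10$, that is,
$X_J^2\le10\cD_J(z)$. Finally, the energy identity for \eqref{eq:forced} and
\eqref{eq:F} with $y=z$ give
\begin{align*}
 \tfrac12\norm{z(t_1)}_*^2+\cD_J(z)
 &\le\tfrac12\norm{z(t_0)}_*^2+\vartheta X_J\norm{z(t_0)}_*+\vartheta X_J^2\\
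 &\le\norm{z(t_0)}_*^2+\cD_J(z).
\end{align*}
Thus $\norm z_*^2$ at most doubles in time $\tau$. An interval of length one is
covered by $\lceil1/\tau\rceil$ such steps.
\end{proof}

We now return to $L^1$. The loss of a power of $N$ does no harm here.

\begin{lemma}\label{lem:L1}
If $C_1$ is sufficiently large, $\abs\eps\le\eps_0$ and $t_1-t_0\le1$, then
$\norm{U_\eps(t_1,t_0)}\le e^{C\ell}$. If in addition $\eps$ is real, then
$U_\eps(t_1,t_0)$ preserves positivity and has norm one.
\end{lemma}

\begin{proof}
For every $\eps$, equation \eqref{eq:linear} conserves $\int z\,dx$. Note that
$a_k\le2a_0$ for all $k$. For real $\eps$ and $z\ge0$ we therefore have
\[
 \sum_k(\mu_k+\eps m_k)*(a_kz)\ge(\sigma-C\abs\eps)\,\gamma*(a_0z)\ge0.
\]
So the generator is a positive operator minus a bounded multiplication
operator. This proves the second assertion.

Let $\eps$ be complex and put $\chi_x=\mathbf 1_{x+Q}$. By
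Lemma~\ref{lem:energy} and \eqref{eq:norms},
$\norm{U_\eps(t_1,t_0)\chi_x}_2\le C\sqrt N$. On the space
$L^1(e^{\abs{y-x}}dy)$ the generator has norm at most $CN$. Hence the $L^1$
norm of $U_\eps(t_1,t_0)\chi_x$ outside a ball of radius $CN$ about $x$ is at
most $C$. Using the Cauchy--Schwarz inequality inside the ball, we get
\begin{equation}\label{eq:bump}
 \norm{U_\eps(t_1,t_0)\chi_x}_1\le CN^{(d+1)/2}.
\end{equation}

The absolutely continuous part of $\gamma$ has density
$12\cdot4^{-d}\chi_0$. Put $\mathcal K(t)z=12\cdot4^{-d}\sigma\,\chi_0*(a_0z)$,
and let $V_\eps$ be the solution operator obtained by subtracting $\mathcal K$
from the generator. Since $\mu_0\ge\sigma\gamma$, solutions of this modified
equation satisfy
\[
 \frac d{dt}\norm z_1
 \le\bigl(C\abs\eps-12\cdot2^{-d}\sigma\bigr)\norm{a_0z}_1\le0.
\]
Thus $\norm{V_\eps}\le1$. By Duhamel's formula,
\[
 U_\eps(t_1,t_0)=V_\eps(t_1,t_0)
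 +\int_{t_0}^{t_1}U_\eps(t_1,t)\mathcal K(t)V_\eps(t,t_0)\,dt.
\]
Now $\mathcal K(t)z$ is a superposition of the functions $\chi_x$ with total
weight at most $CN\norm z_1$. By \eqref{eq:bump} we conclude that
$\norm{U_\eps(t_1,t_0)}\le CN^{(d+3)/2}\le e^{C\ell}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $t_1-t_0\le1$ and write $U_\eps=U_\eps(t_1,t_0)$. If $\norm w_1\le1$ and
$\norm\phi_\infty\le1$, the entire function
$\zeta\mapsto\int\phi\,U_{\eps_0\zeta}w\,dx$ is bounded by $e^{C\ell}$ on the
unit disc and by $1$ on its real diameter. In the upper half disc, the harmonic
measure of the circular arc is
$\frac2\pi\arg\frac{1+\zeta}{1-\zeta}\le2\abs\zeta$, and the lower half disc is
symmetric. The maximum principle for the logarithm of the modulus (the
two-constants theorem; see \cite{Ransford}) gives
$\norm{U_{\eps_0\zeta}}\le e^{C\ell\abs\zeta}$. Thus, for a sufficiently large
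constant $C_2$,
\begin{equation}\label{eq:two}
 \norm{U_\eps}\le2\quad\text{for }\abs\eps\le r:=\frac{\sigma}{C_2\ell^2}.
\end{equation}

We next use positivity to show that $\norm{U_\eps}-1$ is of second order in
$\eps$. Let $w\ge0$ with $\int w\,dx=1$, and expand
$U_{r\zeta}w=\sum_{n\ge0}\zeta^nw_n$. The functions $w_n$ are real, and
$\norm{w_n}_1\le2$ by \eqref{eq:two}. Conservation gives $\int w_0\,dx=1$ and
$\int w_1\,dx=0$. Put $M=\sum_n2^{-n}\abs{w_n}$, so that $\norm M_1\le4$. For
almost every $x$ the series converges uniformly in $\abs\zeta\le1/2$, its sum
is nonnegative for real $\zeta$, and the terms with $n\ge2$ contribute at most
$4\abs\zeta^2M$ in modulus. Therefore
\begin{equation}\label{eq:positive}
 w_0+\zeta w_1+4\zeta^2M\ge0\quad\text{for }-\tfrac12\le\zeta\le\tfrac12.
\end{equation}
Since $\abs{w_1}\le2M$, we may take $\zeta=-w_1/(8M)$ where $M>0$. This gives
$w_1^2\le16w_0M$, which is the classical bound of Glaeser for the derivative of
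a nonnegative function. For complex $\abs\zeta\le1/2$ it follows that
\begin{align*}
 \abs{w_0+\zeta w_1}^2
 &\le w_0^2+2w_0\bigl(w_1\Real\zeta+8\abs\zeta^2M\bigr)\\
 &\le\bigl(w_0+w_1\Real\zeta+8\abs\zeta^2M\bigr)^2.
\end{align*}
The last bracket is nonnegative by \eqref{eq:positive}. Hence
\[
 \abs{U_{r\zeta}w}\le w_0+w_1\Real\zeta+12\abs\zeta^2M,
\]
and integration gives $\norm{U_{r\zeta}w}_1\le1+48\abs\zeta^2$. The norm of an
operator on $L^1$ can be computed on nonnegative functions, as one sees from
simple functions. So $\norm{U_{r\zeta}}\le1+48\abs\zeta^2$ for
$\abs\zeta\le1/2$.

Divide $[0,T]$ into $n=\lceil T\rceil$ equal intervals. On the circle
$\abs\eps=r/(2\sqrt n)$ we have $\norm{U_\eps(T,0)}\le(1+12/n)^n\le e^{12}$.
By Cauchy's estimate, the derivative at $\eps=0$ has norm at most
$2e^{12}\sqrt n/r$.
\end{proof}

\subsection{The upper bound}
We now halve the mesh size.

\begin{lemma}\label{lem:halving}
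For admissible $u_0$ and $h,t>0$, with $\varrho=\varrho(h,t)$,
\[
 \norm{S_h(t)u_0-S_{h/2}(t)u_0}_1\le
 C\varrho\log^3\Bigl(2+\frac{\sqrt{t\norm{A'}_{L^\infty(I)}}}\varrho\Bigr)
 \BV{u_0}.
\]
\end{lemma}

\begin{proof}
\emph{Scaling.} Put $\eta=\varrho^2/t$, so that $\eta\ge\omega(h)^2$. Take $h$
as the unit of length and $h^2/\eta$ as the unit of time. The final time
becomes $T=\varrho^2/h^2\ge1$, and the two mesh sizes become $\lambda=1$ and
$\lambda=1/2$. The nonlinearities become $\tilde A=A/\eta$ and
$\tilde f=hf/\eta$. By \eqref{eq:omega},
$|\tilde f'|^2\le\tilde A'+|\tilde f'|$, whence
$|\tilde f'|^2\le2\tilde A'+1$. In this proof we let
\[
 g_0(v)=\tilde A(v)+v,\qquad g_{\pm i}=\pm\tilde f_i^\pm,\qquad
 N=3+\norm{A'}_{L^\infty(I)}/\eta,\qquad\ell=\log N.
\]
Then, almost everywhere on $\R$,
\begin{equation}\label{eq:gk}
 1\le g_0'\le N,\qquad0\le g_k'\le\sqrt{2g_0'}\quad(k\ne0).
\end{equation}
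The ratio $\norm\cdot_1/\BV\cdot$ scales like a length, $h\sqrt T=\varrho$, and
$\ell$ is at most twice the logarithm in the statement. So it suffices to bound
the distance between the two rescaled solutions at time $T$ by
$C\ell^3\sqrt T\BV{u_0}$.

\emph{A path of equations.} Fix $\lambda\in\{1,1/2\}$. For $0\le s\le1$ put
$\sigma=N^{-1}+(1-N^{-1})s$ and, in the notation \eqref{eq:measures},
\[
 \mu_0=(1-\sigma)\mu_0^\lambda+\sigma\gamma,\qquad
 \mu_k=(1-s)\mu_k^\lambda+s\mu_k^1\quad(k\ne0).
\]
Let $v^s$ solve \eqref{eq:jump} with these measures and with initial value
$u_0$. The function $v^1$ is the same for both values of $\lambda$. The
equation for $v^0$ arises from the rescaled scheme by adding
$\cL_{\mu_0^\lambda}v$, then removing $\cL_{\mu_0^\lambda}(g_0(v)/N)$, and then
adding $\cL_\gamma(g_0(v)/N)$. By Lemma~\ref{lem:visc}, each of these three
steps changes the solution at time $T$ by at most $C\sqrt T\BV{u_0}$. It
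remains to prove that
\begin{equation}\label{eq:path}
 \norm{v^1(T)-v^0(T)}_1\le C\ell^3\sqrt T\BV{u_0}.
\end{equation}

The measures $\mu_k$ satisfy \ref{A1}. To check the last condition there, note
that
\[
 \abs{\hat\mu_{\pm i}^\lambda(\xi)-\hat\mu_{\pm i}^\lambda(0)}^2
 =\lambda^{-2}(2-2\cos\lambda\xi_i).
\]
This is bounded by $\hat\mu_0^\lambda(0)-\hat\mu_0^\lambda(\xi)$ and also, by
\eqref{eq:gamma}, by $C(\hat\gamma(0)-\hat\gamma(\xi))$. Hence it is at most
$Cp(\xi)$. Since $s\le\sigma$, we also have
$s^2\abs{\hat\mu_k^1(\xi)-\hat\mu_k^1(0)}^2\le Cp(\xi)$.

\emph{The derivative of the generator.} We claim that, for smooth $\phi$,
\begin{equation}\label{eq:mk}
 \partial_s\cL_{\mu_k}\phi=\sum_{i=1}^dm_k^i*\partial_i\phi,
\end{equation}
where for each $i$ the family $(m_k^i)_k$ satisfies \ref{A2}. If $\nu$ is a
signed measure on $[-1,1]$ with mass zero, its primitive
$\check\nu(y)=\nu((-\infty,y])$ is bounded and supported in $[-1,1]$, and
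\begin{equation}\label{eq:primitive}
 \nu*\phi=\check\nu*\phi',\qquad
 \int\check\nu\,dy=-\int y\,d\nu,\qquad
 \int y\,\check\nu\,dy=-\frac12\int y^2d\nu.
\end{equation}
The convolution kernels of $\cL_\gamma$ and $\cL_{\mu_0^\lambda}$ are the sums
over $i=1,\dots,d$ of
\begin{gather*}
 \gamma_1^{\otimes(i-1)}\otimes12(\gamma_1-\delta_0)
 \otimes\delta_0^{\otimes(d-i)},\\
 \delta_0^{\otimes(i-1)}\otimes
 \lambda^{-2}(\delta_\lambda+\delta_{-\lambda}-2\delta_0)
 \otimes\delta_0^{\otimes(d-i)},
\end{gather*}
respectively. Both middle factors are symmetric, with mass $0$ and second
moment $2$. If we replace them by their primitives, we obtain two measures with
mass $0$ and first moment $-e_i$, by \eqref{eq:primitive}. Let $m_0^i$ be the
first minus the second, multiplied by $1-N^{-1}$. For $k=\pm i$ let
\[
 m_k^i=\delta_0^{\otimes(i-1)}\otimes\check\nu\,dy
 \otimes\delta_0^{\otimes(d-i)},\qquad
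 \nu=\delta_{\pm1}-\delta_0-\lambda^{-1}(\delta_{\pm\lambda}-\delta_0).
\]
This measure has mass zero, since $\nu$ has first moment zero. Let all the
other $m_k^i$ vanish. Then \eqref{eq:mk} holds. Every one-dimensional factor
above is dominated by $C\gamma_1$, so $\abs{m_k^i}\le C\gamma$. This proves the
claim.

\emph{Linearization.} In proving \eqref{eq:path} we may replace $g_k$ and $u_0$
by mollifications. Indeed, \eqref{eq:gk} is preserved, by Jensen's inequality.
The mollified $g_k$ converge uniformly, hence so do the solutions, by
Gronwall's inequality, and \eqref{eq:path} passes to the limit by Fatou's
lemma. The mollification of $u_0$ is removed by $L^1$ contraction.

After mollification, \eqref{eq:jump} is an ordinary differential equation in
the space of bounded uniformly continuous functions, with a right-hand side
that is $C^1$ in $(v,s)$. We may therefore differentiate $v^s$ with respect to
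$s$ and with respect to translations of $u_0$. Fix $s$ and put $a_k=g_k'(v^s)$.
These functions satisfy \ref{A3}. By translation invariance and \eqref{eq:mk},
the functions $w^i=\partial_iv^s$ and $z=\partial_sv^s$ solve
\begin{align*}
 w^i_t&=\sum_k\cL_{\mu_k}(a_kw^i),&w^i(0)&=\partial_iu_0,\\
 z_t&=\sum_k\cL_{\mu_k}(a_kz)+\sum_{i,k}m_k^i*(a_kw^i),&z(0)&=0.
\end{align*}
Let $U_\eps^i$ be the solution operator of \eqref{eq:linear} with
$m_k=m_k^i$. Since $\cL_{m_k^i}$ is convolution with $m_k^i$, Duhamel's formula
shows that
\[
 z(T)=\sum_{i=1}^d\partial_\eps U^i_\eps(T,0)\big|_{\eps=0}\,\partial_iu_0.
\]
Proposition~\ref{prop:linear} now gives
$\norm{\partial_sv^s(T)}_1\le C\sigma^{-1}\ell^2\sqrt T\BV{u_0}$. As
$\int_0^1\sigma^{-1}ds\le2\ell$, this proves \eqref{eq:path}.
\end{proof}

To finish the proof of the upper bound, put
\[
 \psi(\varrho)=\varrho\log^3\Bigl(2+\varrho^{-1}
 \sqrt{t\norm{A'}_{L^\infty(I)}}\Bigr).
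\]
For $0<\theta\le1$ we have
$\psi(\theta\varrho)\le C\theta(1+\abs{\log\theta})^3\psi(\varrho)
\le C\sqrt\theta\,\psi(\varrho)$. By \eqref{eq:omega}, $\omega(h)/\sqrt h$ is
nondecreasing in $h$. With $h_n=2^{-n}h$, this gives
$\varrho(h_n,t)\le2^{-n/2}\varrho(h,t)$. Hence, by Lemma~\ref{lem:halving},
\[
 \norm{S_{h_n}(t)u_0-S_{h_{n+1}}(t)u_0}_1
 \le C2^{-n/4}\psi(\varrho(h,t))\BV{u_0}.
\]
The right side is summable in $n$, uniformly on bounded time intervals. By
Lemma~\ref{lem:limit}, $S_{h_n}(t)u_0$ converges to the entropy solution
$u(t)$. Summing over $n$ and adding \eqref{eq:initial}, we obtain the upper
bound in \eqref{eq:result}.

\subsection{The lower bound}
We linearize about a constant state. Let $c$ be an interior point of $I$ at
which $A$ and all the $f_i^\pm$ are differentiable, with
$(f_i^+)'(c)-(f_i^-)'(c)=\abs{f_i'(c)}$. Almost every $c$ has this property.
Choose $i$ with $\abs{f_i'(c)}=\abs{f'(c)}$, and set
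\[
 a=A'(c),\qquad b=a+\tfrac12h\abs{f'(c)}.
\]
Let $\chi$ be the indicator function of a cube of side $R$ with edges parallel
to the axes. For $\xi>0$,
\[
 \frac{\abs{\hat\chi(\xi e_i)}}{\BV\chi}=\frac{\abs{\sin(R\xi/2)}}{d\,\xi}.
\]
Take $u_0=c+\theta\chi$ with $\theta>0$ small. The functions $v=(u-c)/\theta$
and $v_h=(u_h-c)/\theta$ are bounded in $L^1\cap L^\infty$, uniformly in time
and in $\theta$. Hence
$\theta^{-1}(A(u)-A(c))-av\to0$ in $L^1$ as $\theta\to0$, uniformly in time.
The same holds for the other nonlinear terms of \eqref{eq:main} and
\eqref{eq:scheme}. We take Fourier transforms of the two equations and solve
the resulting scalar differential equations. As $\theta\to0$, this gives
\begin{align*}
 \abs{\hat v(t,\xi e_i)}&\to e^{-ta\xi^2}\abs{\hat\chi(\xi e_i)},\\
 \abs{\hat v_h(t,\xi e_i)}&\to
 e^{-4tbh^{-2}\sin^2(h\xi/2)}\abs{\hat v_h(0,\xi e_i)}.
\end{align*}
The difference of the left sides is at most
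$\norm{v(t)-v_h(t)}_1\le\cE(h,t)\BV\chi$ in modulus. If $R$ is a multiple of
$h$, we can choose the cube as a union of cells, so that $v_h(0)=\chi$. Then
\begin{equation}\label{eq:fourier}
 \cE(h,t)\ge\frac{\abs{\sin(R\xi/2)}}{d\,\xi}
 \abs{e^{-ta\xi^2}-e^{-4tbh^{-2}\sin^2(h\xi/2)}}.
\end{equation}

Taking $\xi=2\pi/h+\pi/R$ and letting $R\to\infty$, we get
\[
 \cE(h,t)\ge\frac h{2\pi d}\bigl(1-e^{-4\pi^2ta/h^2}\bigr).
\]
On the other hand, $\hat v_h(t,2\pi e_i/h)=0$ for every cube, because $v_h$ is
constant on cells. The choice $R=h/2$, $\xi=2\pi/h$ therefore gives
\[
 \cE(h,t)\ge\frac h{2\pi d}\,e^{-4\pi^2ta/h^2}.
\]
Adding the two inequalities, we obtain
\begin{equation}\label{eq:lowerh}
 \cE(h,t)\ge\frac h{4\pi d}.
\end{equation}

Next we show that, if $b>0$,
\begin{equation}\label{eq:loweromega}
 \sqrt t\,\frac{b-a}{\sqrt b}\le C\bigl(\cE(h,t)+h\bigr).
\end{equation}
This is clear if $tb\le h^2$. Otherwise choose a multiple $R$ of $h$ with
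$\sqrt{tb}\le R\le2\sqrt{tb}$, and put $\xi=\pi/R$. Then
$\pi^2/4\le tb\xi^2\le\pi^2$, and so
\[
 e^{-ta\xi^2}-e^{-tb\xi^2}\ge e^{-\pi^2}t(b-a)\xi^2\ge\frac{b-a}{Cb}.
\]
The last exponential in \eqref{eq:fourier} differs from $e^{-tb\xi^2}$ by at
most $tbh^2\xi^4/12\le Ch/R$. Thus \eqref{eq:fourier} implies
\eqref{eq:loweromega}. Finally,
\[
 \frac{b-a}{\sqrt b}\ge\frac12\,\frac{h\abs{f'(c)}}{\sqrt{A'(c)+h\abs{f'(c)}}}.
\]
We take the essential supremum over $c$ in \eqref{eq:loweromega} and use
\eqref{eq:lowerh}. This gives $\varrho\le C\cE(h,t)$ and completes the proof of
the main theorem. \qed

\begin{proof}[Proof of the main corollary]
Put $\beta=1/(2-2\alpha)\in[1/2,1]$. The quotient in \eqref{eq:omega} is
bounded both by $\sqrt{h\abs{f'}}$ and by $h\abs{f'}/\sqrt{A'}$. We use the
first bound where $A'\le h^{2\beta}$ and the second elsewhere. Under
\eqref{eq:alpha} this gives $\omega(h)\le\max(\sqrt K,K)h^\beta$, and the first
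assertion follows from \eqref{eq:result}.

For the converse we may assume $\alpha>0$, so that $\beta>1/2$. By the lower
bound in \eqref{eq:result}, there is a constant $K_1$ with
$\omega(h)\le K_1h^\beta$ for $0<h\le1$. Using rational $h$ and continuity, we
see that at almost every point of $I$,
\[
 \frac{h\abs{f'}}{\sqrt{A'+h\abs{f'}}}\le K_1h^\beta
 \quad\text{for all }0<h\le1.
\]
Where $\abs{f'}\le A'$, inequality \eqref{eq:alpha} holds because $A'$ is
bounded. Where $\abs{f'}>A'$, letting $h\to0$ shows that $A'>0$. We may then
take $h=A'/\abs{f'}$, which gives
$\abs{f'}\le(\sqrt2K_1)^{1/\beta}(A')^\alpha$.
\end{proof}

\section{Examples}\label{sec:examples}

By the \emph{order} of the scheme we mean the supremum of all $\beta$ such that
$\cE(h,t)=\mathcal O(h^\beta)$. By the main corollary it equals
$1/(2-2\alpha_*)$, where $\alpha_*$ is the supremum of the exponents
$\alpha\le1/2$ for which \eqref{eq:alpha} holds.

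Consider first
\[
 u_t+(u^n)_x=(u^m)_{xx},\qquad0\le u\le1,
\]
with real $m,n\ge1$. The order is
\[
 1\quad\text{if }m\le2n-1,\qquad\qquad
 \frac{m-1}{2(m-n)}\quad\text{if }m>2n-1.
\]
Every number in $[1/2,1]$ arises in this way. For the Burgers flux $n=2$, the
scheme is of first order up to $m=3$, of order $3/4$ for $m=4$, and of order
$2/3$ for $m=5$.

If $f=0$, then $\omega=0$ and the order is one for every $A$, in every
dimension. This applies to $A(u)=\frac12\max(u,0)^2$, the function used in the
numerical test of \cite{KKR}. That test is posed on a bounded interval and uses
Euler time steps, so our theorem does not cover it literally. The rate observed
there does agree with the order proved here for the Cauchy problem.

Finally, the proof applies without change to any splitting
$f_i=f_i^++f_i^-$ into a nondecreasing and a nonincreasing Lipschitz function,
provided that $\abs{f'}$ is replaced throughout by
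$\max_i\bigl((f_i^+)'-(f_i^-)'\bigr)$. For the Lax--Friedrichs splitting this
quantity is a positive constant, so the order is $1/2$ as soon as the essential
infimum of $A'$ is zero. For the equation $u_t+(u^2)_x=(u^2)_{xx}$ with
$0\le u\le1$, the Engquist--Osher scheme thus has order one, while the
Lax--Friedrichs scheme has order one half.

\end{document}
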